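# Asymptotic Stability of Cusped Solitary Waves in Hyperelastic Rods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hyperelastic rod equation with material parameter $\gamma>1$. In this range the solitary waves have a cusp, where the slope is infinite. We prove that these waves are asymptotically stable in the energy space $H^1$, within the class of conservative solutions. The perturbation need not satisfy any further condition of sign, smoothness or decay, and integrability is not used. The main step is a Liouville theorem. It is obtained by linearizing the flow with respect to a transportation distance, and proving a virial inequality across the cusp.

## 1 - Introduction

Waves in a thin compressible hyperelastic rod are modeled by Dai's equation [D], [DH]
$$v_t-v_{txx}+3vv_x=\gamma\,(2v_xv_{xx}+vv_{xxx}).\tag{1.1}$$
We fix $\gamma>1$ and set
$$u=\gamma v,\qquad b=1/\gamma,\qquad a=1-b,\qquad \theta=\tfrac32b-1,\qquad G(x)=\tfrac12e^{-|x|}.$$
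In terms of the energy density $\mu=u^2+u_x^2$, the equation becomes
$$u_t+(u^2/2+P)_x=0,\qquad P=G*(\mu/2+\theta u^2).\tag{1.2}$$
Smooth solutions also satisfy
$$\mu_t+(u\mu+K)_x=0,\qquad K=2uP-bu^3.\tag{1.3}$$
The solitary waves of speed $c>0$ are $c\varphi(x-ct)$, where $\varphi$ is even, decreases on $[0,\infty)$, and solves
$$(1-\varphi)\,\varphi'^2=\varphi^2(1-b\varphi),\qquad\varphi(0)=1.\tag{1.4}$$
See [DH], [L]. Near the crest $1-\varphi$ is of order $|x|^{2/3}$. Hence $\varphi\in H^1$, but $\varphi'$ is unbounded. Such waves are called *cuspons*.

For $\gamma<1$, equation (1.1) has smooth solitary waves, whose orbital stability was proved in [CS2]. For $\gamma=1$ it is the Camassa–Holm equation. Its peakons are orbitally stable [CS1], and asymptotically stable among solutions for which $u-u_{xx}$ is a nonnegative finite measure [Mo]. This condition forces a bounded slope and thus excludes cuspons. The asymptotic stability of smooth Camassa–Holm solitons is studied in [CLLW].

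To our knowledge, the only earlier stability theorem for cuspons is due to Palacios [P]. It gives orbital stability, for the integrable Camassa–Holm equation with linear dispersion. We know of no result on the asymptotic stability of a cusped wave, and of no stability result for the waves (1.4). The value $\gamma=3$ is of separate interest, because (1.2) is then the regularized Burgers equation of [GJCP]. This is the scalar analogue of a shallow water system for which the stability of cusped waves was raised as a question in [PPDC].

Here we prove asymptotic stability for every $\gamma>1$. We follow the strategy of Martel and Merle [MM], which reduces the problem to a Liouville theorem for solutions that do not radiate. The usual proof of such a theorem linearizes the equation in a Sobolev norm, and this fails at a cusp. Indeed, a translation by $h$ moves $\varphi$ by about $|h|^{1/6}$ in $H^1$, and by about $|h|^{2/3}$ in $L^\infty$.

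We therefore compare two profiles by transporting a mass carried by one graph onto the other, a technique of Bressan and Fonte [BF]. Our mass is $dx+\mu$, and our transport plan is the monotone one, described by the adapted variable of [BCZ]. In this variable the cuspon is smooth and the flow can be linearized. The linear problem is then settled by a virial identity. As in Martel's work [Ma], it is expressed through a dual unknown. Its weight vanishes at the cusp, and we show that the resulting quadratic form is positive for all $\gamma>1$.

Solutions near a cuspon can concentrate energy, so $\mu$ must be treated as a measure.

**Definition.** A *conservative solution* is a family $(u(t),\mu_t)$, $t\in\mathbb R$, such that:

- $u(t)\in H^1$, $\ \sup_t\mu_t(\mathbb R)<\infty$, and $\nu_t:=\mu_t-(u^2+u_x^2)\,dx$ is a nonnegative measure;
- $u$ is continuous in $(t,x)$, and $t\mapsto\mu_t$ is vaguely continuous;
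- (1.2) and (1.3) hold in the sense of distributions.

By Holden and Raynaud [HR], every initial datum in $H^1$ generates such a solution, with $\nu_0=0$ and $\nu_t=0$ for a.e. $t$. Our theorems apply to all conservative solutions, and uniqueness is not needed. For $\psi\in H^1$ we write
$$\operatorname{dist}\big((u,\mu),\psi\big)^2=\|u-\psi\|_{H^1}^2+\nu(\mathbb R)=\mu(\mathbb R)-2\langle u,\psi\rangle_{H^1}+\|\psi\|_{H^1}^2.\tag{1.5}$$

The first theorem is preliminary. Its proof adapts the arguments of [CS1] and [P].

**Theorem 1.** *Given $c,\alpha>0$, there exists $\delta>0$ such that every conservative solution with $\operatorname{dist}((u(0),\mu_0),c\varphi)\le\delta$ satisfies*
$$\sup_{t\in\mathbb R}\ \inf_{x_0\in\mathbb R}\ \operatorname{dist}\big((u(t),\mu_t),\,c\varphi(\cdot-x_0)\big)\le\alpha.\tag{1.6}$$

We call a solution *localized* if, for some function $x_0(t)$,
$$\lim_{R\to\infty}\ \sup_{t\in\mathbb R}\ \mu_t\big(\{|x-x_0(t)|>R\}\big)=0.$$

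**Theorem 2.** *Given $c>0$, there exists $\alpha>0$ such that every localized conservative solution satisfying (1.6) is a cuspon. Namely, $u=c'\varphi(x-x_0-c't)$ for some $c'>0$ and $x_0\in\mathbb R$, and $\nu_t\equiv0$.*

**Theorem 3.** *Given $0<\beta<c$, there exists $\delta>0$ with the following property. For every conservative solution with $\operatorname{dist}((u(0),\mu_0),c\varphi)\le\delta$, there are a speed $c_+>0$ and a $C^1$ function $X$ such that, as $t\to+\infty$,*
$$\dot X(t)\to c_+,\qquad \big\|u(t)-c_+\varphi(\cdot-X(t))\big\|^2_{H^1(\beta t,\infty)}+\nu_t\big((\beta t,\infty)\big)\to0.\tag{1.7}$$
*Moreover, $c_+\to c$ as $\delta\to0$.*

Negative speeds are covered by the symmetry $u\mapsto-u(t,-x)$. We do not treat the cuspons that occur for $\gamma<0$, or equations with linear dispersion.

Section 2 contains the conservation laws and the proof of Theorem 1. The transportation distance is introduced in Section 3, and Section 4 controls the flux of energy away from the wave. In Section 5 we prove a weighted inequality, which is applied in Section 6 to the linearized equations. Theorems 2 and 3 are proved in Section 7.

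## 2 - Conserved quantities and orbital stability

The equations are invariant under the scaling $(u,\mu_t)\mapsto(cu(ct,\cdot),c^2\mu_{ct})$ and under the reflection $(t,x)\mapsto(-t,-x)$. We can thus take $c=1$.

Every conservative solution satisfies $|P|+|P_x|\le C\,G*\mu$. Hence $u,P,K$ are bounded, $K$ is bounded in $L^1$, and $u_t$ is bounded in $L^2$. By a cutoff argument, (1.3) yields
$$\frac d{dt}\int\psi\,d\mu_t=\int(\psi_t+u\psi_x)\,d\mu_t+\int K\psi_x\,dx\tag{2.1}$$
for all bounded $C^1$ functions $\psi$ with bounded derivatives.

A superscript $h$ will denote convolution in $x$ with a standard even mollifier supported in $[-h,h]$. By the Cauchy–Schwarz inequality,
$$\big|uu^h_x-(uu_x)^h\big|+|u_x^h|\int_{x-h}^{x+h}|u_x|\ \le\ C\int_{x-h}^{x+h}u_x^2.\tag{2.2}$$
The right side is bounded. For each $t$ it tends to zero with $h$, uniformly in $x$.

**Lemma 1.** *(i) The quantities $E=\mu_t(\mathbb R)$ and $F=\int u\,d\mu_t-a\int u^3dx$ are constant in time.*

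*(ii) Any sequence of conservative solutions with bounded $E$ has a subsequence converging to a conservative solution. Here $u_n\to u$ locally uniformly and, for every $t$, $u_n(t)\to u(t)$ weakly in $H^1$ and $\mu_{n,t}\to\mu_t$ vaguely.*

**Proof. 1.** For $E$, take $\psi=1$ in (2.1). For $F$, take $\psi=u^h$. Since $(G')^h$ is odd, $\int(G'*\mu)^h\,d\mu=0$. Letting $h\to0$ and using (2.2), we find
$$\frac d{dt}\int u\,d\mu=-\theta\int(G'*u^2)\,d\mu+\int Ku_x\,dx=(2\theta-1)\int u^2P_x\,dx.$$
Since $2\theta-1=-3a$, this equals $a\frac d{dt}\int u^3dx$.

**2.** The bounds on $u_x$ and $u_t$ in $L^2$ make the $u_n$ equicontinuous. By (2.1), the maps $t\mapsto\int\psi\,d\mu_{n,t}$ are equi-Lipschitz for each $\psi\in C_c^1$. This gives the subsequence. The inequality $\nu_t\ge0$ persists by lower semicontinuity. Since $P_n\to P$ pointwise and boundedly, both equations pass to the limit. ∎

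On each half line we shall often use $s=\varphi(x)\in(0,1)$ as a coordinate. We write
$$r=1-s,\qquad V(s)=s^2(1-bs)=s^2(r+as),\qquad p=\sqrt{V/r},\qquad e=s^2+p^2.$$
Then $\varphi'=-p\operatorname{sign}x$, and $e$ is the energy density of $\varphi$. A star will mark quantities associated with the cuspon. From (1.4),
$$2r\varphi''=V'+p^2,\qquad P_*=s-\frac{s^2}2,\qquad K_*=re,\tag{2.3}$$
$$Q_*:=\partial_xP_*=r\varphi',\qquad\partial_xQ_*=\frac{V'-p^2}2.\tag{2.4}$$
Indeed, $r\varphi'$ is absolutely continuous across the origin, and the stated $P_*$ satisfies $P_*-\partial_x^2P_*=e/2+\theta s^2$. These formulas also show that $\varphi(x-t)$ is a conservative solution.

**Proof of Theorem 1.** Suppose that $u$ attains a positive maximum $m$ at $x=0$. Expanding the square, one checks that
$$mE-F-\Gamma m^3=\int(m-u)\,d\nu+\int\Big(\sqrt{m-u}\;u_x+u\sqrt{m-bu}\,\operatorname{sign}x\Big)^2dx,\tag{2.5}$$
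where the constant $\Gamma$ is defined by
$$\Gamma m^3=4\int_0^ms\sqrt{(m-s)(m-bs)}\,ds.$$
Differentiating this relation at $m=1$ gives $E(\varphi)=3\Gamma$. By (2.5), $F(\varphi)=2\Gamma$.

If the theorem fails, Lemma 1 provides pairs $(u_n,\mu_n)$ with $E_n\to3\Gamma$ and $F_n\to2\Gamma$, at distance at least $\alpha$ from all translates of $\varphi$. Since $F_n>0$, the function $u_n$ has a positive maximum $m_n$, which we place at the origin. Along a subsequence $m_n\to m$, and the left side of (2.5) tends to $-\Gamma(m-1)^2(m+2)$. Hence $m=1$ and the right side tends to zero.

Any weak limit $u$ of the $u_n$ therefore satisfies
$$u(0)=1,\qquad\big((1-u)^{3/2}\big)_x=\tfrac32\,u\sqrt{1-bu}\,\operatorname{sign}x.$$
Since $b<1$, we have $u<1$ for small $x\ne0$, and separation of variables gives $u=\varphi$. By (1.5), $\operatorname{dist}((u_n,\mu_n),\varphi)\to0$, a contradiction. ∎

We call a solution *$\alpha$-close* if it satisfies (1.6) with $c=1$. Fix an odd function $\chi\in C_c^\infty$, supported in $\{1\le|x|\le2\}$, with $\int\varphi\chi'\,dx=1$.

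**Lemma 2.** *For $\alpha$ small, every $\alpha$-close solution admits a $C^1$ function $X$ such that*
$$\int u\,\chi(x-X)\,dx=0,\qquad \dot X=\frac{\int(u^2/2+P)\,\chi'(x-X)\,dx}{\int u\,\chi'(x-X)\,dx}.\tag{2.6}$$
*As $\alpha\to0$, both $\operatorname{dist}((u(t),\mu_t),\varphi(\cdot-X(t)))$ and $\dot X(t)-1$ tend to zero, uniformly in $t$ and in the solution.*

**Proof.** The function $x_0\mapsto\int\varphi\,\chi(x-x_0)\,dx$ has a simple zero at the origin. The function $\int u\,\chi(x-x_0)\,dx$ is $C^1$ in $(t,x_0)$, and for each $t$ it is $C^1$-close to a translate of the first one. Let $X(t)$ be its unique zero near the center of the wave. Since $t\mapsto u(t)$ is continuous in $L^2$, the implicit function theorem shows that $X\in C^1$. Differentiation gives (2.6). The last assertion follows from the continuity of translations in $H^1$ and the identity $\varphi^2/2+P_*=\varphi$. ∎

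## 3 - A transportation distance

Consider an $\alpha$-close solution. In this section $x$ denotes the coordinate in the frame centered at $X(t)$. Define
$$M(t,x)=\mu_t\big((-\infty,x)\big)-E/2,\qquad y(t,\xi)=\sup\{x:\ x+M(t,x)\le\xi\},$$
$$N=\xi-y,\qquad U=u(t,y).$$
The map $y$ pushes Lebesgue measure forward to $dx+\mu_t$. Both $y$ and $N$ are nondecreasing and 1-Lipschitz in $\xi$. Moreover $|N|\le E/2$ and $|U_\xi|\le1/2$.

The function $H=P_x+M/2$ is continuous, with $H_x=S:=P-\theta u^2$. We keep the letters $P,K,S$ for their compositions with $y$, and set
$$Q=H(t,y)-N/2,\qquad\lambda=U-K-\dot X.$$
Unless $y$ is an atom of $\mu_t$, one has $N=M(t,y)$ and $Q=P_x(t,y)$.

**Lemma 3.** *The functions $U,N$ are Lipschitz in $(t,\xi)$. Almost everywhere,*
$$U_t+\lambda U_\xi=-Q,\qquad N_t+\lambda N_\xi=-K,\tag{3.1}$$
$$P_\xi=Q\,y_\xi,\qquad(Q+N/2)_\xi=S\,y_\xi.\tag{3.2}$$

**Proof.** The identities (3.2) follow by a change of variables, because $y_\xi=0$ a.e. on the preimage of the atoms.

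By (2.1), $M_t+(u-\dot X)\mu=-K$. Write $(u\mu)^h=(u+\varepsilon_1)\mu^h$, where $|\varepsilon_1|\le\int_{x-h}^{x+h}|u_x|\le C\sqrt h$. With $D=\partial_t+(u+\varepsilon_1-\dot X)\partial_x$, we obtain
$$DM^h=-K^h,\qquad Du^h=-H^h+M^h/2+\varepsilon_2,$$
where $\varepsilon_2$ is bounded by (2.2).

Let $y^h$ be the inverse of $x\mapsto x+M^h$, so that $|y^h-y|\le h$. By the chain rule, $M^h(y^h)$ and $u^h(y^h)$ solve transport equations in $(t,\xi)$ with the above right sides and with velocity $u+\varepsilon_1-\dot X-K^h$. Their $\xi$-derivatives are bounded by 1, so they are uniformly Lipschitz. Letting $h\to0$ proves (3.1). ∎

The functions $\lambda,Q,K$ are continuous, and $\lambda$ is Lipschitz in $\xi$. Hence (3.1) holds along every characteristic $\dot\xi=\lambda$.

We now check that the cuspon is smooth in the variable $\xi$. The function $\rho=\sqrt r\,\operatorname{sign}x$ solves the regular equation
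$$\rho_\xi=\frac{\sqrt V}{2(r+K_*)}>0,\qquad\text{where }\ s=1-\rho^2,\quad K_*=V+rs^2.$$
Therefore
$$U_*=1-\rho^2,\qquad Q_*=-\rho\sqrt V,\qquad\lambda_*=-(r+K_*),\qquad\frac1{\varphi'}=-\frac\rho{\sqrt V}\tag{3.3}$$
are smooth, and so are $N_*$ and $y_*$. Furthermore,
$$\sup\lambda_*<0,\qquad\lambda_*\partial_\xi=-r\,\partial_x.\tag{3.4}$$
The functions $U_*$, $P_*$, $Q_*$, $\partial_\xi N_*$, $\lambda_*+1$ and all their derivatives are $O(e^{-|\xi|})$.

Differences at equal values of $\xi$ will be denoted by a tilde, as in $\tilde U=U-U_*$. We measure the distance from the cuspon by
$$d=\sup_{t,\xi}\big(|\tilde U|+|\tilde N|\big).\tag{3.5}$$
Since $\tilde y=-\tilde N$, this is the largest displacement in a monotone transport of the mass $dx+\mu_t$, placed on the graph of $u$, onto the corresponding mass on the graph of $\varphi$. We have $|\tilde y|\le\sup|M-M_*|$, so $d\to0$ as $\alpha\to0$. The source terms satisfy a Lipschitz estimate in this distance.

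**Lemma 4.** *For $\alpha$ small, $|\dot X-1|\le Cd$ and*
$$|\tilde P(\xi)|+|\tilde Q(\xi)|\le C|\tilde N(\xi)|+C\int e^{-|\xi-\xi'|}\Big(|\tilde N|+(|U|+U_*)|\tilde U|\Big)(\xi')\,d\xi'.\tag{3.6}$$

**Proof.** Integration of (3.2) gives
$$(P+Q)(\xi)=\int_\xi^\infty A\,\big(N_\xi/2+\theta U^2y_\xi\big)(\xi')\,d\xi',\qquad A=e^{y(\xi)-y(\xi')}\le e^Ee^{-|\xi-\xi'|}.$$
Consequently,
$$\tilde P+\tilde Q=\int_\xi^\infty\Big[\tfrac12(A-A_*)N_\xi+\theta(AU^2-A_*U_*^2)\,y_\xi+A_*\big(\tfrac12-\theta U_*^2\big)\tilde N_\xi\Big]d\xi'.$$
In the first two terms we use $0\le N_\xi,y_\xi\le1$ and
$$|A-A_*|\le Ce^{-|\xi-\xi'|}\big(|\tilde N(\xi)|+|\tilde N(\xi')|\big).$$
In the last term we integrate by parts. The same argument applies to $P-Q$ on $(-\infty,\xi)$, proving (3.6).

Since $\varphi$ and $P_*$ are smooth near the support of $\chi$, on this support $|u(x)-\varphi(x)|+|P(x)-P_*(x)|\le Cd$. The bound on $\dot X$ follows from (2.6). ∎

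## 4 - Localization of the energy

The next estimate is a monotonicity formula of the kind used in [MM] and [EM]. We return to the fixed frame and define
$$\Psi(x)=\frac2\pi\arctan e^{x/2},\qquad I_R(t)=\int\Psi\big(x-X(t)-R\big)\,d\mu_t.$$

**Lemma 5.** *Let $0<\beta\le1/2$. There exist $\alpha,C>0$ such that every $\alpha$-close solution satisfies, for all $R\ge0$,*
$$I_R(t_0)\le\int\Psi\big(x-X(t_0)-R-\beta(t-t_0)\big)\,d\mu_t+Ce^{-R/2}\qquad(t\le t_0),\tag{4.1}$$
$$\int\Psi\big(x-X(t_0)+R-\beta(t-t_0)\big)\,d\mu_t\le I_{-R}(t_0)+Ce^{-R/2}\qquad(t\ge t_0).\tag{4.2}$$

**Proof.** Let $\dot Y=\beta$. By (2.1),
$$\frac d{dt}\int\Psi(x-Y)\,d\mu_t=\int(u-\beta)\Psi'\,d\mu_t+\int K\Psi'\,dx.$$
Here $|K|\le C|u|\,(G*\mu+u^2)$. Moreover $G*\Psi'\le2\Psi'$, because $|\Psi''|\le\Psi'/2$.

If $R_0$ is large and $\alpha$ is small, then $|u|$ is as small as we wish on $\{|x-X|>R_0\}$. The contribution of $u$ and $K$ on this set is then absorbed by $-\beta\int\Psi'd\mu_t$. The remaining set contributes at most $Ce^{-|Y-X|/2}$.

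We may assume $\dot X\ge3/4$. For both lines in (4.1)–(4.2), we then have $|Y-X|\ge R+|t-t_0|/4$. Integration in time completes the proof. ∎

A localized $\alpha$-close solution is also localized around $X(t)$, because a fixed amount of energy stays near this point. Taking $\beta=1/2$, letting $t\to-\infty$ in (4.1), and using the reflection $(t,x)\mapsto(-t,-x)$, we obtain:

**Lemma 6.** *For $\alpha$ small, every localized $\alpha$-close solution satisfies*
$$\mu_t\big(\{|x-X(t)|>R\}\big)\le Ce^{-R/2},\qquad|u(t,x)|\le Ce^{-|x-X(t)|/4},$$
*where $C$ depends only on $\gamma$.*

## 5 - A weighted inequality

The virial identity will produce the quadratic form
$$\mathcal Q(z,\zeta)=\int_0^1r\,\big[Vz_s^2+2z^2-3as\,(z-\zeta)^2\big]\,ds,$$
where $z$ is a function of $s$ and $\zeta$ is a number. Using $p^2-s^2=as^3/r$, we define
$$\omega=r\Big(p_s-\frac sp\Big)=\frac a2\,\frac{s(3-2s)}{\sqrt{r(r+as)}},\qquad E_0=\int_0^1\Big(p+\frac{s^2}p\Big)ds.\tag{5.1}$$
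All integrals in this section are over $(0,1)$.

**Lemma 7.** *Let $z\in C^1(0,1)$ be bounded, with $\int rs^2z_s^2<\infty$. If $\zeta=0$ or $\zeta=E_0^{-1}\int z\omega$, then*
$$\mathcal Q(z,\zeta)\ge\frac1{50}\int rz^2.$$

**Proof. 1.** Set $\bar z=6\int rsz$. The Jacobi operator $-(rs)^{-1}\partial_s\,r^2s^2\partial_s$ has eigenvalues $j(j+3)$, $j\ge0$. Hence
$$\int rs\,(z-\bar z)^2\le\frac14\int r^2s^2z_s^2.$$
Let $\sigma=rs^2(s+r/4)$. Since $a<1$, we have $rV-\frac34a\,r^2s^2\ge a\sigma$. Therefore
$$\mathcal Q\ge\mathcal N-\frac a2(\bar z-\zeta)^2,\qquad\mathcal N:=a\int\sigma z_s^2+2\int rz^2.\tag{5.2}$$
By the Cauchy–Schwarz inequality, $\bar z^2\le3\int rz^2$. If $\zeta=0$, this gives $\mathcal Q\ge\mathcal N/4$.

**2.** Now let $\zeta=E_0^{-1}\int z\omega$, and put $\kappa=E_0^{-1}\int\omega$. Integration by parts gives $E_0-\int\omega=\int s/p$. Since $p\ge s$,
$$0<1-\kappa\le1/E_0.\tag{5.3}$$
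Another integration by parts gives
$$\bar z-\zeta=(1-\kappa)\bar z-\int\tau z_s,\qquad\tau(s)=\int_s^1\Big(\frac\omega{E_0}-6\kappa rs\Big).\tag{5.4}$$
The last integrand has mean zero, and $\omega/(rs)$ is increasing in $s$. Hence $\tau\ge0$.

Let $T(s)=E_0^{-1}\int_s^1\omega$. Since $T\le\kappa$,
$$\tau=T-\kappa r^2(1+2s)\le T\,s^2(3-2s).$$
The bounds $s(3-2s)\le9/8$ and $r+as\ge a$ yield $T\le\frac98\sqrt{ar}/E_0$. Thus $\tau\le(\frac98)^2s\sqrt{ar}/E_0$, and
$$\int\frac{\tau^2}\sigma\le\Big(\frac98\Big)^4\frac a{E_0^2}\int\frac{ds}{s+r/4}=\Big(\frac98\Big)^4\,\frac{4\ln4}3\,\frac a{E_0^2}\le2.98\,\frac a{E_0^2}.\tag{5.5}$$

**3.** Since $r+as\le1$,
$$E_0=\int\frac{s(2r+as)}{\sqrt{r(r+as)}}\ge\int\frac{s(2r+as)}{\sqrt r}=\frac8{15}(1+2a).$$
From $(1+2a)^2\ge8a$ we deduce $a/E_0^2\le225/512$. By (5.3)–(5.5) and the Cauchy–Schwarz inequality,
$$\frac a2(\bar z-\zeta)^2\le\Big[\frac{3a}4(1-\kappa)^2+\frac12\int\frac{\tau^2}\sigma\Big]\mathcal N\le\frac{225}{512}\,(0.75+1.49)\,\mathcal N\le0.99\,\mathcal N.$$
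Together with (5.2), this proves the lemma. ∎

## 6 - The linearized equations

The linearization of (3.1)–(3.2) at the cuspon is a system for $\hat U,\hat N,\hat P,\hat Q$ and a function $k(t)$, which is the variation of $\dot X$:
$$\begin{aligned}
\hat U_t+\lambda_*\hat U_\xi+\hat\lambda\,\partial_\xi U_*&=-\hat Q,\\
\hat N_t+\lambda_*\hat N_\xi+\hat\lambda\,\partial_\xi N_*&=-\hat K,\\
(\hat P-Q_*\hat y)_\xi&=\hat Q\,\partial_\xi y_*-\hat y\,\partial_\xi Q_*,\\
(\hat Q+\hat N/2-S_*\hat y)_\xi&=\hat S\,\partial_\xi y_*-\hat y\,\partial_\xi S_*.
\end{aligned}\tag{6.1}$$
Here
$$\hat y=-\hat N,\qquad\hat K=2U_*\hat P+(2P_*-3bU_*^2)\hat U,\qquad\hat S=\hat P-2\theta U_*\hat U,\qquad\hat\lambda=\hat U-\hat K-k.$$
For $x=y_*(\xi)\ne0$, the variations of $u,M,P$ at a fixed point $x$ are
$$\eta=\hat U-\varphi'\hat y,\qquad m=\hat N-e\hat y,\qquad\Pi=\hat P-Q_*\hat y.\tag{6.2}$$
In general $\eta$ and $m$ are unbounded at the cusp.

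**Lemma 8.** *Consider a distributional solution of (6.1) on $\mathbb R^2$, with $k\in L^\infty$ and $\hat U,\hat N$ continuous. Assume that*
$$|\hat U|+|\hat N|+|\hat P|+|\hat Q|\le Ce^{-|\xi|/4},\qquad\int\eta\chi\,dx=0\quad\text{for all }t.\tag{6.3}$$
*Then $\hat U=\hat N=0$.*

**Proof. 1.** It suffices to treat the mollifications of the solution in time. Since $\sup\lambda_*<0$, the system (6.1) can be solved for the $\xi$-derivatives. By induction, the four unknowns are smooth on $\mathbb R^2$, and each of their derivatives is $O(e^{-|\xi|/4})$. These bounds, and all those below, are uniform in $t$.

Define the dual unknown
$$Z=\Pi-r\eta=\hat P-r\hat U.$$
We substitute (6.2) in (6.1), using (2.3), (2.4) and (3.4). For $x\ne0$ this gives $\Pi_x=\hat Q-\hat y\,\partial_xQ_*$ and
$$\begin{aligned}
&\eta_t+Z_x=k\varphi',\\
&m_t-rm_x+e(\eta-k)+2\varphi\Pi+(2P_*-3b\varphi^2)\eta=0,\\
&\Pi-\Pi_{xx}=m_x/2+2\theta\varphi\eta.
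\end{aligned}\tag{6.4}$$
These are the linearizations of (1.2)–(1.3) in the moving frame.

**2.** We first eliminate the variation $\vartheta=m_x-2\varphi\eta-2\varphi'\eta_x$ of $\nu$. For smooth $u$ and $\mu$, equation (1.2) implies
$$(u^2+u_x^2)_t+\big(u(u^2+u_x^2)+K\big)_x=u_x\nu.$$
By (1.3), $\nu_t+(u\nu)_x=-u_x\nu$. The same computation, applied to (6.4), gives $\vartheta_t-(r\vartheta)_x=-\varphi'\vartheta$. Equivalently,
$$(r^2\vartheta)_t-r\,(r^2\vartheta)_x=0.$$
The curves $\dot x=-r$ escape to infinity backward in time from $x>0$, and forward in time from $x<0$. Since $\vartheta$ decays there, $\vartheta=0$.

Now set
$$f=\frac\eta{\varphi'}=\frac{\hat U}{\varphi'}-\hat y,\qquad B=2Vf_x=2r(\varphi'\eta_x-\varphi''\eta).$$
Since $\vartheta=0$, the last equation in (6.4) gives
$$Z-Z_{xx}=r\eta_{xx}-\varphi'\eta_x-(V''/2+\varphi'')\eta.$$
Differentiating the first identity in (2.3), we have $2r\varphi'''=(V''+4\varphi'')\varphi'$. It follows that, on each half line,
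$$B_s=2(Z-Z_{xx}),\qquad B_t=-2V\varphi'Z_{ss},\qquad\text{where }\ \partial_s=\frac1{\varphi'}\partial_x.\tag{6.5}$$

**3.** We record the behavior at the endpoints. By (3.3), (3.4) and (6.4), the functions
$$Z,\qquad f,\qquad Z_s=k-f_t,\qquad rB=-2V\lambda_*f_\xi$$
are smooth in $\xi$, hence in $\rho$, across the cusp. Let $Z_0(t)$ be the value of $Z$ at the cusp, and write
$$Z=Z_0+rw=sZ_0+rz,\qquad z=w+Z_0.$$
Then $-w$ is an average of $Z_s$ over $(s,1)$, so $w$ is smooth in $\rho$. Thus, as $s\to1$,
$$w=O(1),\qquad w_s=O(r^{-1/2}),\qquad B=O(r^{-1}).\tag{6.6}$$
As $s\to0$, the decay found in Step 1 gives
$$w\to-Z_0,\qquad w_s=O(s^{-3/4}),\qquad B=O(s^{5/4}).\tag{6.7}$$
The bounds on $B$ hold for $B_t$ as well. We denote by $z_\pm(t,s)$ the restrictions of $z$ to the half lines $\pm x>0$.

**4.** Next we derive a constraint on $Z_0$. Consider
$$\Lambda=\frac{m-ef}2+\varphi\Big(Z_x+\frac B{2\varphi'}\Big).$$
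We have $m_x=e_xf+2p^2f_x$, and (2.3) gives $V(\varphi/\varphi')_x=(s^2-p^2)/2$. Together with (6.5), these identities yield
$$\Lambda_x=\varphi Z+\varphi'Z_x\qquad(x\ne0).$$
On the other hand, by (6.2) and (2.4),
$$\Lambda=\frac{\hat N}2+\varphi\hat Q-\frac{\hat U}{2\varphi'}\,(s^2+V+sV').$$
Hence $\Lambda$ is continuous at the cusp and vanishes at infinity. Summing over the two half lines, we obtain
$$\sum_\pm\int_0^1\Big(\frac spZ+pZ_s\Big)ds=0.$$
Inserting $Z=sZ_0+rz$ and integrating by parts, we conclude that
$$Z_0=\frac1{E_0}\int_0^1\frac{z_++z_-}2\,\omega\,ds.\tag{6.8}$$

**5.** The virial functional is
$$\mathcal I(t)=\int\operatorname{sign}x\ \frac{rB^2}V\,dx.$$
Its integrand is $O(|x|^{-2/3})$ at the origin and $O(e^{-|x|/2})$ at infinity, and so is the time derivative of the integrand. Thus $\mathcal I$ is bounded and, by (6.5),
$$\dot{\mathcal I}=4\sum_\pm\int_0^1rBZ_{ss}\,ds.$$
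We use the first equation in (6.5) and the identities
$$rZ_{ss}=(r^2w_s)_s,\qquad Z_{xx}=p^2Z_{ss}+\tfrac12(p^2)_sZ_s,\qquad r^2(p^2)_s=rV'+V.$$
They give
$$\begin{aligned}
rBZ_{ss}={}&\partial_s\Big[Br^2w_s+Vr^2w_s^2-\tfrac12(rV'+V)w^2-2Z_0r^2w-r^3w^2\Big]\\
&-rVw_s^2-r(2-3as)w^2-4Z_0rw.
\end{aligned}$$
By (6.6)–(6.7), the bracket tends to $-\frac a2w(1)^2$ as $s\to1$, and to $Z_0^2$ as $s\to0$. Since $2\int rw^2+4Z_0\int rw+Z_0^2=2\int rz^2$, on each half line we find
$$\int_0^1rBZ_{ss}\,ds=-\mathcal Q(z_\pm,Z_0)-\frac a2\,w(1)^2.$$
The parallelogram law gives
$$\sum_\pm\mathcal Q(z_\pm,Z_0)=2\mathcal Q\Big(\frac{z_++z_-}2,Z_0\Big)+2\mathcal Q\Big(\frac{z_+-z_-}2,0\Big).$$
By (6.8), Lemma 7 applies to both terms. Therefore
$$\dot{\mathcal I}\le-\frac2{25}\int_0^1r\,(z_+^2+z_-^2)\,ds.\tag{6.9}$$

**6.** Since $\mathcal I$ is bounded, the right side of (6.9) tends to zero along a sequence $t_j\to+\infty$, and along a sequence $t_j\to-\infty$. The functions $z_\pm$ are bounded and $\omega\in L^1$, so (6.8) gives $Z_0(t_j)\to0$. By the uniform bounds on derivatives, $Z(t_j)\to0$ in $C^2_{\rm loc}(\mathbb R\setminus\{0\})$. Integrating (6.5) from $s=0$, we see that $B(t_j)\to0$ pointwise. By dominated convergence, $\mathcal I(t_j)\to0$.

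Being monotone, $\mathcal I$ vanishes identically. Hence $z_\pm=0$, $Z=0$ and $B=0$. The function $f$ is then constant on each half line, and it is continuous at the cusp. Thus $\eta=f(t)\varphi'$, and (6.3) forces $\eta=0$. By Step 2, $m_x=0$, so $m=0$ by decay. Since $m=(1+e)\hat N$, we conclude that $\hat N=0$ and $\hat U=0$. ∎

## 7 - Proof of the main theorems

**Proof of Theorem 2. 1.** Suppose that there are localized $\alpha_n$-close solutions, with $\alpha_n\to0$, none of which is a cuspon. After a scaling by factors tending to 1, we can assume that each has energy $E(\varphi)$. Their distances (3.5) satisfy $d_n\to0$. Moreover $d_n>0$, since otherwise the solution would be a cuspon by Lemma 4.

We omit the index $n$ from the solutions. All constants below are independent of $n$. By Lemma 6 and the equality of the energies,
$$|U|+|\tilde N|\le Ce^{-|\xi|/4}.\tag{7.1}$$
By (3.1),
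$$\tilde U_t+\lambda\tilde U_\xi=-\tilde Q-\tilde\lambda\,\partial_\xi U_*,\qquad\tilde N_t+\lambda\tilde N_\xi=-\tilde K-\tilde\lambda\,\partial_\xi N_*.\tag{7.2}$$
Lemma 4 gives $|\tilde P|+|\tilde Q|+|\tilde\lambda|\le Cd_n$. In particular, $\lambda$ is negative and bounded away from zero. By (7.1), $|\tilde K|\le Cd_ne^{-|\xi|/4}$.

We integrate the second equation in (7.2) along characteristics, from $+\infty$ if $\xi\ge0$ and from $-\infty$ if $\xi<0$. This gives $|\tilde N|\le Cd_ne^{-|\xi|/4}$. By (3.6), the same bound holds for $\tilde P$ and $\tilde Q$. Integrating the first equation in the same way, we arrive at
$$|\tilde U|+|\tilde N|+|\tilde P|+|\tilde Q|\le Cd_n\,e^{-|\xi|/4}.\tag{7.3}$$

**2.** We claim that $W_n=(\tilde U,\tilde N)/d_n$ is precompact for locally uniform convergence. By (3.2),
$$(\tilde P-Q_*\tilde y)_\xi=\tilde Q\,y_\xi-\tilde y\,\partial_\xi Q_*,\qquad(\tilde Q+\tilde N/2-S_*\tilde y)_\xi=\tilde S\,y_\xi-\tilde y\,\partial_\xi S_*.\tag{7.4}$$
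After division by $d_n$, the two functions in parentheses are therefore bounded and Lipschitz in $\xi$, uniformly in $n$ and $t$. We use them to express $\tilde P$ and $\tilde Q$ in (7.2). Along characteristics, this yields
$$\frac{dW_n}{d\xi}=\mathbf A(\xi)W_n+\frac{g_n(t,\xi)}\lambda+O(d_n),\qquad\mathbf A(\xi)=\begin{pmatrix}0&-1/2\\0&0\end{pmatrix}+O(e^{-|\xi|}).$$
Here $\mathbf A$ is smooth and independent of $n$, while the $g_n$ are uniformly bounded and uniformly Lipschitz in $\xi$.

Let $\Phi(\xi,L)$ be the propagator of $\mathbf A$. The constant part of $\mathbf A$ has square zero and the remainder decays exponentially. Hence $|\Phi(\xi,L)|\le CL$ for $\xi$ in a compact set and $L$ large.

Follow the characteristic $\xi(\cdot)$ backward from $(t,\xi)$, until it reaches $L$ at a time $t_L$. Then
$$W_n(t,\xi)=\Phi(\xi,L)W_n(t_L,L)+\int_{t_L}^t\Phi\big(\xi,\xi(t')\big)\,g_n\big(t',\xi(t')\big)\,dt'+O_L(d_n).$$
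By (7.3), the first term is $O(Le^{-L/4})$. In the integral we can replace the characteristic and its hitting time by those of $\lambda_*$, with an error $O_L(d_n)$. The resulting integrals are Lipschitz in $(t,\xi)$, uniformly in $n$. Since $L$ is arbitrary, the claim follows.

**3.** Translate each solution in time so that $|\tilde U|+|\tilde N|\ge d_n/2$ at some point $(0,\xi_n)$. By (7.3), the $\xi_n$ are bounded. Along a subsequence,
$$W_n\to(\hat U,\hat N)\ne0$$
locally uniformly. We can also assume that $\tilde P/d_n$, $\tilde Q/d_n$ and $(\dot X-1)/d_n$ converge weakly-$*$ to $\hat P$, $\hat Q$ and $k$.

Divide (7.2) and (7.4) by $d_n$. Apart from terms $O(d_n)$, the nonlinear remainders are products of $\tilde U_\xi$ or $\tilde N_\xi$ with one of
$$\tilde\lambda/d_n,\qquad\tilde Q/d_n,\qquad\tilde S/d_n.$$
By Step 2, each of these three sequences is the sum of a locally uniformly convergent sequence and a bounded sequence which is uniformly Lipschitz in $\xi$. Moreover $\tilde U,\tilde N\to0$ uniformly, with bounded $\xi$-derivatives. The products thus tend to zero in distributions, by weak convergence for the first summand and by integration by parts for the second. Hence the limit solves (6.1).

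Finally, at $x=y(t,\xi)$ in the moving frame,
$$u-\varphi=\tilde U-\big(\varphi(y)-\varphi(y_*)\big).$$
Therefore $(u-\varphi)/d_n\to\eta$ uniformly on the support of $\chi$, for each $t$. By (2.6) and (7.3), the conditions (6.3) hold. Lemma 8 gives $(\hat U,\hat N)=0$, a contradiction. ∎

**Proof of Theorem 3. 1.** We may assume $c=1$ and $\beta\le1/2$. By Theorem 1, for $\delta$ small the solution is $\alpha$-close, with $\alpha$ as small as we need. We apply Lemma 5 with $\beta/2$ in place of $\beta$, and define
$$E_+=\limsup_{t\to+\infty}\ \mu_t\big((\beta t,\infty)\big).$$
In (4.1) take $t=0$ and let $t_0\to+\infty$. In (4.2) fix $t_0$ and let $t\to+\infty$. For $R\ge0$ we obtain
$$\limsup_{t\to+\infty}I_R(t)\le Ce^{-R/2},\qquad I_{-R}(t_0)\ge E_+-Ce^{-R/2}\quad\text{for all }t_0.\tag{7.5}$$
Since $X(t)-\beta t\to+\infty$, we also have
$$\limsup_{t\to+\infty}I_{-R}(t)\le E_+.\tag{7.6}$$

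**2.** Let $t_n\to+\infty$, and translate the solution so that $(t_n,X(t_n))$ becomes the origin. By Lemma 1, a subsequence converges to a conservative solution $(\bar u,\bar\mu)$. We can also assume that $X(t_n+t)-X(t_n)\to\bar X(t)$ locally uniformly. The distance (1.5) is lower semicontinuous under this convergence. Hence $(\bar u(t),\bar\mu_t)$ is uniformly close to $\varphi(\cdot-\bar X(t))$.

By the first bound in (7.5), no energy is lost at $+\infty$ in the limit. Thus, for all real $R$ and $t$,
$$\bar I_R(t):=\int\Psi\big(x-\bar X(t)-R\big)\,d\bar\mu_t=\lim_{n\to\infty}I_R(t_n+t).$$
For $R\ge0$, (7.5) and (7.6) give
$$\bar I_R(t)\le Ce^{-R/2},\qquad E_+-Ce^{-R/2}\le\bar I_{-R}(t)\le E_+.$$
The limit solution is therefore localized, with energy $E_+$.

By Theorem 2, it is a cuspon $c_+\varphi(x-x_0-c_+t)$. Its speed is determined by $c_+^2E(\varphi)=E_+$, independently of the sequence. Closeness to $\varphi$ implies that $x_0$ is small, and that $c_+\to1$ as $\delta\to0$. Passing to the limit in (2.6) gives $\int\varphi(x-x_0)\chi\,dx=0$, hence $x_0=0$.

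**3.** The limit is the same for all sequences. As $t\to+\infty$, it follows that $u(t,\cdot+X(t))\to c_+\varphi$ weakly in $H^1$, and that the translated measures converge vaguely to $c_+^2e\,dx$. By (2.6), $\dot X\to c_+$.

Set $\psi=c_+\varphi(\cdot-X(t))$. The second quantity in (1.7) equals
$$\mu_t\big((\beta t,\infty)\big)-2\langle u(t),\psi\rangle_{H^1(\beta t,\infty)}+\|\psi\|^2_{H^1(\beta t,\infty)}.$$
Since $X(t)-\beta t\to+\infty$, its upper limit is $E_+-2E_++E_+=0$. ∎
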